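\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\newtheorem*{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\numberwithin{equation}{section}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\sA}{\mathscr A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}

\title[Ruelle zeta function at zero]{Ruelle zeta function at zero for generic metrics in all dimensions}
\author{Claude}
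\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for an open and dense set of negatively curved metrics on a closed oriented manifold of any dimension, the order of the Ruelle zeta function at zero is given by an explicit formula in the Betti numbers. The same holds for Anosov metrics and for contact Anosov flows. This proves a conjecture of Ceki\'c, Delarue, Dyatlov and Paternain.
\end{abstract}

\maketitle

\section{Introduction}

Consider an Anosov flow on a closed manifold, for instance the geodesic flow of a negatively curved metric. Its Ruelle zeta function is the product
\[
\zeta_R(s)=\prod_\gamma(1-e^{-s\ell_\gamma}),\qquad \operatorname{Re}s\gg1,
\]
over primitive closed orbits $\gamma$ with periods $\ell_\gamma$. It continues meromorphically to $\CC$ \cite{GLP,DZ16}. We write $m_R$ for its order at $s=0$, counted as negative for a pole.

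For geodesic flows on negatively curved oriented surfaces, Dyatlov and Zworski \cite{DZ17} proved that $m_R=-\chi(\Sigma)$. Already in dimension three, $m_R$ depends on the metric \cite{CDDP}. We show that in every dimension it is topological once a closed nowhere dense set of metrics is removed. Below, $b_k$ denotes the $k$-th Betti number, a metric is called Anosov if its geodesic flow is, and spaces of metrics and forms carry the $C^\infty$ topology.

\begin{theo}
\textup{1.} Let $\Sigma$ be a closed connected oriented manifold of dimension $d\geq2$. For an open and dense set of Anosov metrics on $\Sigma$,
\begin{equation}\label{e:metric}
m_R=\varepsilon+\sum_{j=1}^d(-1)^{j+1}j\,b_j(\Sigma),\qquad
\varepsilon=\begin{cases}1,&\chi(\Sigma)=0,\\0,&\chi(\Sigma)\neq0.\end{cases}
\end{equation}

\textup{2.} Let $M$ be a closed connected manifold of dimension $2n+1$. Among contact forms on $M$ whose Reeb flow is Anosov with orientable stable and unstable bundles, an open and dense set satisfies
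\begin{equation}\label{e:contact}
m_R=\sum_{k=0}^n(-1)^{k+n}(n+1-k)\,b_k(M).
\end{equation}
\end{theo}

\noindent\textbf{Remarks.}
1. We prove more. On these open dense sets, every generalized resonant form at zero which is annihilated by contraction with the flow is closed, and zero is a semisimple resonance in all degrees; see Proposition~\ref{p:main}. This is Conjecture~1 of Ceki\'c--Delarue--Dyatlov--Paternain \cite{CDDP}, together with the Riemannian version proposed there.

\noindent
2. Negative curvature is an open condition, so \eqref{e:metric} holds for an open and dense set of negatively curved metrics. No pinching is needed, and $\Sigma$ need not carry a locally symmetric metric. The formula gives $4-b_1(\Sigma)$ for $d=3$ and $\varepsilon-\frac d2\chi(\Sigma)$ for even $d$.

\noindent
3. The statement is false for the set of all metrics: hyperbolic $3$-manifolds have $m_R=4-2b_1(\Sigma)$ by Fried \cite{Fr}.

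\medskip

The case $d=2$, and more generally $n=1$, is the result of \cite{DZ17}, and there the exceptional set is empty. It was extended to surfaces with boundary by Hadfield \cite{Ha}, to volume preserving flows by Ceki\'c--Paternain \cite{CP}, and to the nonorientable case by Borns-Weil--Shen \cite{BWS}.

In higher dimensions the closest results are those of \cite{CDDP} and of Humbert--Tao \cite{HT}. The first paper proves the conjecture for generic small conformal and contact perturbations of hyperbolic $3$-manifolds. The second shows that on a connected open set of Anosov metrics its conclusion holds either on an open dense subset or nowhere, and so extends it to the component of a hyperbolic metric in dimension three. For resonant $1$-forms near hyperbolic metrics see K\"uster--Weich \cite{KW}. For Fried's conjecture on the value at zero of twisted zeta functions, which we do not address, see \cite{DGRS,BL}.

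As in \cite{DZ17}, we compute $m_R$ from Pollicott--Ruelle resonant forms, and as in \cite{HT} it is enough to find one good flow in each connected component. A first variation argument, which goes back to \cite{CDDP}, reduces this to showing that certain products of resonant and coresonant forms do not vanish. For metrics, they must not vanish after integration over the fibers of the sphere bundle.

To study the products we make a large deformation of the flow which creates closed orbits with scalar return maps on the unstable space (\S\S\ref{s:scalar},\ref{s:choice}). Near an orbit joining two of them, the product rescales to a tensor product (\S\ref{s:rescale}). The main difficulty is that other points of the fiber could cancel this contribution. We remove them by averaging over a family of metrics (\S\ref{s:fiber}). This works because the singularities of resonant forms move with the orbits when the flow is perturbed, a fact expressed by the wavefront set bound in Lemma~\ref{l:wf}.

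The use of primitive forms is suggested by Rumin's complex \cite{Ru}, and the use of homoclinic orbits by the twisting condition of Bonatti--Viana \cite{BV}. Logarithmic cutoffs like the one in Lemma~\ref{l:deform} are familiar from Gromov's local flexibility lemma, see \cite{BH}.

\section{Ingredients}

\subsection{Wavefront sets}

For a closed cone $\Gamma$ in a cotangent bundle minus the zero section, $\cD'_\Gamma$ is the space of distributional sections with wavefront set in $\Gamma$, with its usual seminorms. We use three facts from \cite[\S8.2]{Ho}. The uniformity in them comes from the proofs given there.

\begin{enumerate}
\item[(W1)] Suppose that $\Phi_j\to\Phi$ in $C^\infty$, $u\in\cD'_\Gamma$, and $d\Phi^T$ does not vanish on $\Gamma$. Let $\Gamma'$ be a closed conic neighborhood of $\Phi^*\Gamma$. Then, over compact sets, $\Phi_j^*\Gamma\subset\Gamma'$ for large $j$, and $\Phi_j^*u\to\Phi^*u$ in $\cD'_{\Gamma'}$.
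\item[(W2)] If $\Gamma_1\cap(-\Gamma_2)=\emptyset$, multiplication is sequentially continuous from $\cD'_{\Gamma_1}\times\cD'_{\Gamma_2}$ to $\cD'_\Gamma$, where $\Gamma=\Gamma_1\cup\Gamma_2\cup(\Gamma_1+\Gamma_2)$.
\item[(W3)] Suppose that $D(t,z)$ ranges over a bounded subset of $\cD'_\Gamma$, and that over a compact set $K\times K'$ no covector in $\Gamma$ has zero $dt$ component. Then for each $R$ there are $C,R'$ such that
\[
\Big\|\int\rho(t)D(t,\cdot)\,dt\Big\|_{C^R(K')}\leq C\|\rho\|_{C^{R'}},\qquad \operatorname{supp}\rho\subset K.
\]
\end{enumerate}

A closed form in $\cD'_\Gamma$ on a closed manifold is the sum of a smooth closed form and the differential of a form in $\cD'_\Gamma$ \cite[Lemma~2.1]{DZ17}. So for closed forms $u,v$ with wavefront sets as in (W2), $\int u\wedge v$ is the Poincar\'e pairing of their cohomology classes.

\subsection{Contact forms and metrics}\label{s:settings}

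We treat two settings together. By \cite[Proposition~3.1]{DZ17} we may assume that $n\geq2$.

In the \emph{contact setting}, $\sA$ is the set of contact forms in part~2 of the Theorem, and we put $\Sigma=M$, $\pi=\mathrm{Id}$. In the \emph{Riemannian setting}, $d=n+1$, $M=(T^*\Sigma\setminus0)/\RR_+$, $\pi:M\to\Sigma$ is the projection, and $\sA$ is the set of Anosov metrics. We identify a metric $g$ with the contact form $\alpha=p\,dq/|p|_g$. In both settings $\sA$ is open in a Fr\'echet space.

Let $X$ be the Reeb field of $\alpha\in\sA$, $\varphi_r$ its flow, and $\ker\alpha=E_u\oplus E_s$ the splitting into Lagrangian unstable and stable bundles. Put $E_0^*=\RR\alpha$ and let $E_u^*,E_s^*$ be the annihilators of $\RR X\oplus E_u$, $\RR X\oplus E_s$. Thus $w\mapsto\iota_wd\alpha$ maps $E_u,E_s$ onto $E_u^*,E_s^*$. The flow is transitive. Hence weak stable and unstable leaves are dense, any two closed orbits are joined by a heteroclinic orbit, and homoclinic points are dense in the stable and unstable manifolds of a closed orbit \cite{FH}.

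We identify real functions $h$ on $\Sigma$ with their pullbacks to $M$ and, for $h>-1$, write
\[
\alpha^h=\alpha/(1+h).
\]
In the Riemannian setting this is the metric $(1+h)^{-2}g$. The Reeb field of $\alpha^h$ is $X+X_h$, where
\begin{equation}\label{e:Xh}
\alpha(X_h)=h,\qquad \iota_{X_h}d\alpha=(Xh)\alpha-dh.
\end{equation}
If $h$ and $dh$ vanish on an orbit, then that orbit persists, and the Hamiltonian of the linearized flow along it changes by the quadratic part of $h$.

In the Riemannian setting, elements of $\ker\alpha$ are the initial data $(Y,\dot Y)$ of normal Jacobi fields. By \cite{Kl} there are no conjugate points, and $E_u,E_s$ are graphs $\dot Y=U_uY$, $\dot Y=U_sY$ of symmetric solutions to the Riccati equation. In particular they are orientable, and $d\pi$ is injective on each of them. The map $\cJ(q,p)=(q,-p)$ satisfies $\cJ^*\alpha=-\alpha$, reverses the flow, and maps no orbit to itself. So a nonclosed geodesic never retraces an arc, and two geodesics which are not equal or opposite meet at only countably many pairs of times.

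We use the following criterion \cite{Le,Wo}: a Reeb flow is Anosov if there is a smooth nondegenerate quadratic form $\cQ$ on $\ker\alpha$ with $\cL_X\cQ>0$. Each $\alpha\in\sA$ has such a form, positive on $E_u$ and negative on $E_s$. In the contact setting we take $\cQ(w)=\int_0^T(|d\varphi_rw|^2-|d\varphi_{-r}w|^2)\,dr$ with $T$ large. In the Riemannian setting we take
\begin{equation}\label{e:Q}
\cQ(Y,\dot Y)=\langle\dot Y-UY,Y\rangle.
\end{equation}
For $U=\frac12(U_u+U_s)$ the Riccati equation gives $\cL_X\cQ=|\dot Y-UY|^2+\frac14|(U_u-U_s)Y|^2$. We then mollify $U$, which changes $U$ and its derivative along $X$ by uniformly small amounts.

\subsection{Resonant forms}\label{s:res}

Let $\Omega^k$ be the bundle of complex $k$-forms on $M$. The generalized resonant forms at zero are
\[
\Res^k=\{u\in\cD'_{E_u^*}(M;\Omega^k):\cL_X^ju=0\text{ for some }j\},\qquad
\Res^k_0=\Res^k\cap\ker\iota_X.
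\]
A subscript $*$ on a space of forms means that $E_u^*$ is replaced by $E_s^*$. We recall the following from \cite{FS,DZ16,DR}; see also \cite[\S2]{CDDP}.

The resolvent $(\cL_X+s)^{-1}:C^\infty\to\cD'$ continues meromorphically from $\operatorname{Re}s\gg1$. Its residue at $0$ is a finite rank projector onto $\Res^k$, whose transpose is the corresponding projector for $-X$. Hence $\int u\wedge v$ is nondegenerate on $\Res^k\times\Res_*^{2n+1-k}$. By Dang--Rivi\`ere \cite[Theorem~2.1]{DR}, taking the cohomology class gives isomorphisms
\begin{equation}\label{e:DR}
H^k(\Res^\bullet,d)\simeq H^k(M;\CC)\simeq H^k(\Res_*^\bullet,d).
\end{equation}
With $P_\gamma$ the linearized return map, the function
\begin{equation}\label{e:zk}
\zeta_k(s)=\exp\Big(-\sum_\gamma\sum_{m\geq1}\frac{e^{-sm\ell_\gamma}\tr\wedge^kP_\gamma^m}{m|\det(I-P_\gamma^m)|}\Big)
\end{equation}
extends to an entire function vanishing at $0$ to order $\dim\Res_0^k$, and
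\begin{equation}\label{e:order}
m_R=\sum_{k=0}^{2n}(-1)^{k+n}\dim\Res_0^k.
\end{equation}

Since $E_u^*$ does not meet the conormal bundles of the stable leaves, a section in $\cD'_{E_u^*}$ can be restricted to these leaves, and by (W1) the restriction depends continuously on the leaf. The volume disintegrates along stable leaves with densities which are smooth on each leaf and vary continuously with all leafwise derivatives; see \cite{We}. The disintegration formula extends from $C^\infty$ to $\cD'_{E_u^*}$ by density. Therefore
\begin{equation}\label{e:unique}
\text{a section in $\cD'_{E_u^*}$ which vanishes on a dense set of stable leaves is zero.}
\end{equation}

\subsection{Families of resonant forms}\label{s:families}

Let $\alpha_t\in\sA$ be a smooth family, with $t\in\RR^N$ small. Fix a small circle around $s=0$ which meets or encloses no other resonance of $X_0$. We use the spaces of Guedes Bonthonneau \cite[\S\S1,3]{GB}; see \cite[\S4.1]{CDDP} for forms. There are a number $r_0$ and an order function $\mathbf m$ with values in $[-1,1]$, equal to $-1$ near $E_u^*$ and to $1$ near $E_s^*$, with the following property. For $t$ small and $s$ on the circle, $(\cL_{X_t}+s)^{-1}$ is uniformly bounded on the Sobolev space $H^{r\mathbf m+l}$ of variable order whenever $r\geq r_0+|l|$. The projectors
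\[
\Pi_t=\frac1{2\pi i}\oint(\cL_{X_t}+s)^{-1}ds
\]
have constant rank. The range of $\Pi_t$ lies in $\cD'_{E^*_{u,t}}$ and contains the space $\Res^k$ of $\alpha_t$. By a \emph{smooth family} of forms we mean $u_t=\Pi_tf_t$ with $f_t(z)$ smooth in $(t,z)$. The same definition applies to $-X_t$.

\begin{lemm}\label{l:tame}
The $t$-derivatives of order $j$ of a smooth family are bounded in $H^{-r_0-j}$. They are microlocally smooth outside $E^*_{u,t}$, locally uniformly in $t$.
\end{lemm}

\begin{proof}
A derivative of order $j$ of the resolvent is a sum of products of resolvents and at most $j$ first order operators. It therefore maps $H^{r\mathbf m+j/2}$ to $H^{r\mathbf m-j/2}$ when $r\geq r_0+j/2$. Taking $r=r_0+j/2$ gives the first claim. Taking $r$ large gives the second one near $E_s^*$. It extends to the complement of $E_{u,t}^*$ by ellipticity and propagation of singularities, applied inductively to the $t$-derivatives of the equation $(\cL_{X_t}+s)w_t=f_t$.
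\end{proof}

Consider a subspace of the range of $\Pi_t$, of its analogue for $-X_t$, or of their tensor product. Suppose that it is cut out by linear equations which, in a basis of smooth families, have coefficients smooth in $t$. By Lemma~\ref{l:tame} these equations may involve integrals of $u_t\wedge v_t$ against smooth forms. The dimension of the subspace is then upper semicontinuous, and if it is constant, each element at $t=0$ extends to a smooth family of elements.

In a Fr\'echet space, every convergent sequence has a subsequence lying on a smooth curve through the limit \cite[\S2.8]{KM}. So such dimensions are upper semicontinuous on $\sA$. In particular, any nonempty subset of $\sA$ has a nonempty relatively open part on which finitely many of them are constant.

We next regard $u_t(z)$ as a distribution in $(t,z)$, with dual variables $(\tau,\xi)$. The flow lifted to the cotangent bundle acts on $\xi$ in the usual way, $\xi\mapsto\xi(r)$, while $\dot\tau=-\langle\xi(r),\partial_tX_t\rangle$. Define the closed invariant cones
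\begin{equation}\label{e:cones}
\begin{aligned}
\Gamma_u&=\Big\{\xi\in E_{u,t}^*\setminus0,\quad\tau=-\int_{-\infty}^0\langle\xi(r),\partial_tX_t\rangle\,dr\Big\},\\
\Gamma_s&=\Big\{\xi\in E_{s,t}^*\setminus0,\quad\tau=\int_0^\infty\langle\xi(r),\partial_tX_t\rangle\,dr\Big\}.
\end{aligned}
\end{equation}

\begin{lemm}\label{l:wf}
If $u_t$ is a smooth family with $\cL_{X_t}u_t=0$, then $\WF(u)\subset\Gamma_u$. The same holds for families associated to $-X_t$, with $\Gamma_s$ in place of $\Gamma_u$.
\end{lemm}

\begin{proof}
Multiply $u$ by a cutoff with small support and take the Fourier transform in local coordinates. Lemma~\ref{l:tame} gives $|\tau|^j|\hat u|\leq C_j\langle\xi\rangle^{r_0+j}$ for all $j$. It also gives $|\tau|^j|\hat u|=O(\langle\xi\rangle^{-\infty})$ for $\xi$ in a conic neighborhood of $E_0^*\oplus E_s^*$. So for any $C,\delta'>0$, $\hat u$ decays rapidly in $(\tau,\xi)$ in the two regions
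\begin{equation}\label{e:regions}
\{\xi\text{ in that conic neighborhood}\},\qquad\{|\xi|\leq C|\tau|^{1-\delta'}\}.
\end{equation}

Fix a nonzero covector outside $\Gamma_u$. Let $\phi$ be a test form supported near its base point, and let $\psi$ be a linear function of local coordinates with $d\psi$ near that covector. We must show that $\langle u,\phi e^{i\lambda\psi}\rangle=O(\lambda^{-\infty})$ uniformly in $\psi$.

As $u$ is invariant, we may pull back $\phi e^{i\lambda\psi}$ by the flow at time $T=\delta\log\lambda$. If $\delta$ is small, derivatives of order $j$ of the new phase and amplitude are $O(\lambda^{(j+1)/20})$. Cut the result into polynomially many pieces of diameter $\lambda^{-1/2}$. On each piece, move the nonlinear part of the phase into the amplitude, whose derivatives of order $j$ are then $O(\lambda^{1+2j/3})$. The Fourier transform of the piece is thus negligible outside a ball of radius $\lambda^{3/4}$ around $\lambda(\tau(-T),\xi(-T))$, where $(\tau,\xi)$ is a value of $d\psi$ on $\operatorname{supp}\phi$. It suffices to show that this ball lies in one of the regions \eqref{e:regions}.

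Write $\xi=\xi_u+\xi'$ with $\xi_u\in E_u^*$, $\xi'\in E_0^*\oplus E_s^*$, and put $\tilde\tau=\tau+\int_{-\infty}^0\langle\xi_u(r),\partial_tX_t\rangle dr$. By the choice of covector, $|\xi'|+|\tilde\tau|\geq c>0$. Hyperbolicity gives $|\xi_u(-T)|\leq C\lambda^{-2\delta'}$ for some $\delta'\in(0,\frac18)$, and $|\xi'(r)|\leq C|\xi'(-T)|$ for $-T\leq r\leq0$. If $|\xi'(-T)|\geq\lambda^{-\delta'}$, the ball lies in the first region. Otherwise
\[
|\xi(-T)|\leq2\lambda^{-\delta'},\qquad \xi'=o(1),\qquad\tau(-T)=\tilde\tau+o(1).
\]
Then $|\tau(-T)|\geq c/2$ and the ball lies in the second region.
\end{proof}

\subsection{Scalar orbits and loops}\label{s:scalar}

For a closed orbit $\gamma$, let $A_\gamma$ be the linearized return map on $E_u$. We call $\gamma$ \emph{scalar} if $A_\gamma=\mu^{-1}I$ with $0<\mu<1$.

Let $f$ be the return map of a scalar orbit on a transversal. Its formal Birkhoff normal form involves only the products $x_iy_j$. Symplectic germs with the same Taylor series at a hyperbolic fixed point are smoothly symplectically conjugate (Sternberg's theorem, see \cite{BLW}). So there are Darboux coordinates $(x,y)\in\RR^n\times\RR^n$ in which
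\[
f=\diag(\mu^{-1}I,\mu I)\circ\exp H_G.
\]
Here $H_G$ is the Hamiltonian field of a smooth function $G$ of the products $x_iy_j$, vanishing to second order in them. Let $G_2$ be the part of $G$ which is quadratic in these products. The two factors commute, and $\mu^{-m}G(\mu^mx,y)=\mu^mG_2+O(\mu^{2m})$. Hence for small $x,y$,
\begin{equation}\label{e:cross}
f^m(\mu^mx,y)=(x',\mu^my'),\qquad
(x',y')=(x,y)+m\mu^mH_{G_2}(x,y)+O_{C^\infty}(m^2\mu^{2m}).
\end{equation}

By a \emph{loop} we mean an orbit $\beta\neq\gamma$ homoclinic to $\gamma$. Following $\beta$ gives a map $F$ from a neighborhood of a point $(x_0,0)$ of the transversal to a neighborhood of a point $(0,y_0)$. Let $A_\beta$ be the upper left $n\times n$ block of $dF(x_0,0)$. It lies in $\GL_n^+(\RR)$, because $E_u$ is orientable and transverse to $E_s$. Another choice of the two points on $\beta$ multiplies $A_\beta$ by a power of $\mu$. In the Riemannian setting $\cJ\beta$ is never a loop, since $\cJ\gamma\neq\gamma$. So in both settings $\pi(\beta)$ is not contained in the projection of the union of $\gamma$ and finitely many other loops, which is a closed set.

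The next lemma prescribes these matrices without leaving a component of $\sA$.

\begin{lemm}\label{l:deform}
Let $\beta$ be a closed orbit, or a loop at a scalar orbit $\gamma$. Let $Z\subset\Sigma$ be a closed set which does not contain $\pi(\beta)$, and which contains $\pi(\gamma)$ in the second case. For each $B\in\GL_n^+(\RR)$ there is a function $h$, vanishing near $Z$ and to second order on $\pi(\beta)$, such that:
\begin{enumerate}
\item $\alpha^{\theta h}\in\sA$ for $0\leq\theta\leq1$;
\item for $\alpha^h$, the matrix $A_\beta$ is a positive multiple of $B$ (in some basis, if $\beta$ is closed);
\item if $\beta$ is a loop, there is an $n^2$-dimensional space of functions $h'$ with the same vanishing properties on which the map $h'\mapsto A_\beta((\alpha^h)^{h'})$ is a local diffeomorphism at $0$.
\end{enumerate}
\end{lemm}

\begin{proof}
Choose a short arc of $\pi(\beta)$ with a neighborhood that avoids $Z$ and is crossed only once by $\pi(\beta)$. Take coordinates $(r,\nu)$ on $\Sigma$ in which the arc is $\nu=0$ and $r$ is time. Suppose that $h_0$ is quadratic in $\nu$, compactly supported in $r$, and
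\begin{equation}\label{e:positive}
\cL_{X_{h_0}}\cQ\geq0\quad\text{on }\pi^{-1}(\{\nu=0\}).
\end{equation}
Put $h=\phi(\epsilon\log(1/|\nu|))h_0$, where $0\leq\phi\leq1$ is smooth, $\phi=0$ on $(-\infty,1]$, and $\phi=1$ on $[2,\infty)$. The $2$-jet of $h$ at $(r,\nu)$ is the value of the cutoff times the $2$-jet of $h_0$ at $(r,0)$, up to $O(\epsilon)$. Since $\cL_{X_h}\cQ$ is linear in the $2$-jet of $h$, we get $\cL_{X+\theta X_h}\cQ>0$ for small $\epsilon$ and all $\theta\in[0,1]$. This gives (1).

The cutoff does not affect the linearized flow along $\beta$. So it remains to find a finite dimensional family of functions $h_0$ satisfying \eqref{e:positive}, on which $A_\beta$ is a submersion at a point where it is a positive multiple of $B$.

In the contact setting, use dual flow invariant frames of $E_u,E_s$ along the arc. Choose $h_0$ so that the linearization of $X_{h_0}$ is $\diag(a(r),-a(r)^T)$, with
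\[
a(r)=\kappa\phi_1(r)I+\dot V(r)V(r)^{-1}.
\]
Here $\phi_1\geq0$ is a cutoff, and $V$ is a path from $I$ to an arbitrary $V_1\in\GL_n^+(\RR)$ with $\dot V$ supported in $\{\phi_1=1\}$. The derivative of $\cQ$ along $\diag(I,-I)$ is $2\cQ(x,0)-2\cQ(0,y)$, which is positive definite. So \eqref{e:positive} holds for large $\kappa$. The new $A_\beta$ is a fixed positive multiple of $A'V_1A''$, with fixed $A',A''\in\GL_n^+(\RR)$. This is what we need.

In the Riemannian setting, take Fermi coordinates and
\[
h_0=-\tfrac12\delta^{-2}\langle S(r/\delta)\nu,\nu\rangle,
\]
where $S\geq0$ is a symmetric matrix function supported in $(0,1)$. Over the arc, the linearization of $X_{h_0}$ fixes $Y$, and \eqref{e:Q} gives $\cL_{X_{h_0}}\cQ=-\operatorname{Hess}h_0(Y,Y)\geq0$. Along $\beta$, the Jacobi equation becomes $\ddot Y=(\delta^{-2}S(r/\delta)+O(1))Y$. As $\delta\to0$, its transfer matrix over $[0,\delta]$, multiplied by $\delta$, converges to
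\[
(Y,\dot Y)\mapsto(0,\Psi Y),\qquad\text{where}\quad\Psi=\dot V(1),\quad\ddot V=SV,\quad V(0)=I,\quad\dot V(0)=0.
\]
For a loop it follows that $\delta A_\beta\to A'\Psi A''$, with fixed matrices $A',A''$. They are invertible because $E_u,E_s$ are transverse to the vertical space $\{Y=0\}$. For a closed orbit and invertible $\Psi$, $\delta$ times the return map converges to a map of rank $n$ which acts on its range as $\Psi A''$. Here $A''$ is the block $\dot Y\mapsto Y$ of the old return map, invertible since there are no conjugate points. So again $\delta A_\beta\to A'\Psi A''$ in suitable bases. The convergence is $C^1$ in any finite set of parameters. Orientability of $E_u$ gives $\det(A'A'')>0$, as soon as some $\Psi$ has positive determinant.

It is therefore enough to realize a positive multiple of any $B'\in\GL_n^+(\RR)$ as $\Psi$, at a point where $\Psi$ is a submersion. Multiplication $(S_1,S_2)\mapsto S_2S_1$ of positive definite matrices is a submersion when $S_2=I$ and $S_1$ is diagonal with distinct entries. Hence products of positive definite matrices form an open subgroup of the connected group $\GL_n^+(\RR)$, so they fill it. Thus we can write $B'=S_l\cdots S_1$ at a point where the product map is a submersion. For the measure $S=\kappa\sum_iS_i\delta_{i/(l+1)}$ we have
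\[
\Psi=\kappa^l(l+1)^{1-l}\big(S_l\cdots S_1+O(\kappa^{-1})\big).
\]
Attaining a given value at a point of submersion is stable under $C^1$ small changes. So it suffices to take $\kappa$ large, then mollify $S$, and then take $\delta$ small.
\end{proof}

\section{Proof}

\subsection{Zeta function and primitive forms}

Write $Lu=d\alpha\wedge u$. For $0\leq k\leq n$ define
\[
\cP^k=\{u\in\Res_0^k:L^{n-k+1}u=0\},\qquad\cH^k=\cP^k\cap\ker d,\qquad
\star u=\alpha\wedge L^{n-k}u.
\]
If $u\in\cH^k$, then $\cL_Xu=0$ and $\star u$ is closed. On forms annihilated by $\iota_X$, the map $L^{n-k}$ is an isomorphism from degree $k$ to degree $2n-k$. The Lefschetz decomposition of such forms is smooth and flow invariant. Therefore
\begin{equation}\label{e:lefschetz}
\Res^k=\Res_0^k\oplus(\alpha\wedge\Res_0^{k-1}),\qquad
\Res_0^\bullet=\bigoplus_{k=0}^n\bigoplus_{j=0}^{n-k}L^j\cP^k.
\end{equation}
The summands with different $k$ are orthogonal to the corresponding coresonant ones, so $\int\star u\wedge v$ is nondegenerate on $\cP^k\times\cP_*^k$.

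We always have
\begin{equation}\label{e:lower}
\dim\cP^k\geq b_k(M).
\end{equation}
Indeed, by \eqref{e:DR} it suffices to show that a closed element $Lu'+\alpha\wedge w$ of $\Res^k$ with no component in $\cP^k$ is exact. Subtracting $d(\alpha\wedge u')$ leaves a closed form $\alpha\wedge w'$ with $w'\in\Res_0^{k-1}$. Then $Lw'=0$, so $w'=0$.

We call $\alpha$ \emph{minimal} if equality holds in \eqref{e:lower} for all $k\leq n$. The main result of this section is the following.

\begin{prop}\label{p:main}
In both settings, the minimal elements form an open and dense subset of $\sA$. For each of them, $d$ vanishes on $\Res_0^\bullet$ and $\cL_X$ vanishes on $\Res^\bullet$.
\end{prop}

This implies the Theorem. Formula \eqref{e:contact} follows from \eqref{e:order} and \eqref{e:lefschetz}. In the Riemannian setting, the Gysin sequence gives $b_k(M)=b_k(\Sigma)$ for $k<n$ and $b_n(M)=b_n(\Sigma)+\varepsilon$. Putting $j=d-k$ and using Poincar\'e duality turns \eqref{e:contact} into \eqref{e:metric}.

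We begin with an inductive step.

\begin{lemm}\label{l:step}
Let $k\leq n$, and assume that $\cP^j=\cH^j$ and $\cP_*^j=\cH_*^j$ for all $j<k$. Then $\alpha\wedge L^{n-k}du=0$ for all $u\in\cP^k$, and the map $\cH^k\to H^k(M;\CC)$ is an isomorphism. The same holds for $\cP_*^k$ and $\cH_*^k$.
\end{lemm}

\begin{proof}
By \eqref{e:lefschetz}, $d$ vanishes on $\Res_0^j$ for $j<k$. So $d\Res^{k-1}=L\Res_0^{k-2}$, and likewise with a subscript $*$. If $u\in\cP^k$, then $L{\star}u=0$, hence $\int\star u\wedge dw=0$ for all $w\in\Res_*^{k-1}$. By nondegeneracy, $0=d{\star}u=-\alpha\wedge L^{n-k}du$.

Now let $u+Lu'+\alpha\wedge w\in\Res^k$ be closed, with $u\in\cP^k$, $u'\in\Res_0^{k-2}$, $w\in\Res_0^{k-1}$. Then $du+Lw=0$. Applying $\alpha\wedge L^{n-k}$ gives $L^{n-k+1}w=0$, so $w=0$ and $du=0$. The closed elements of $\Res^k$ thus form $\cH^k\oplus d\Res^{k-1}$, and \eqref{e:DR} finishes the proof.
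\end{proof}

If $\alpha$ is minimal, Lemma~\ref{l:step} and a count of dimensions give $\cP^k=\cH^k$ and $\cP^k_*=\cH^k_*$ by induction. This proves the second assertion of Proposition~\ref{p:main}. Openness follows from \eqref{e:lower} and the upper semicontinuity of $\dim\cP^k$. For density we use the next lemma. For metrics it is due to Humbert--Tao \cite{HT}; we include a proof which covers both settings.

\begin{lemm}\label{l:analytic}
If a connected component of $\sA$ contains a minimal element, then minimal elements are dense in it.
\end{lemm}

\begin{proof}
Fix a real analytic structure on $\Sigma$. Analytic elements are dense in $\sA$, so the component contains an analytic minimal element. It is joined to any other analytic element of the component by a polygonal path with analytic vertices. Approximating, we get a path of forms or metrics in $\sA$ which is polynomial in $t\in[0,1]$, with analytic coefficients.

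We claim that $\zeta_k(t,s)$ is analytic in $(t,s)$. By \eqref{e:lower}, minimality means that for each $k\leq n$ the Taylor coefficient of $\zeta_k$ at $s=0$ of order $\sum_jb_{k-2j}(M)$ is nonzero. So the claim implies minimality for all but finitely many $t$, and proves the lemma.

Fix $t_0$. Using finitely many analytic transversals, represent the closed orbits by periodic sequences of points, with transition times bounded above and below. The transition maps and times extend holomorphically, in the point and in $t$, to neighborhoods of uniform size. By hyperbolicity, the linearized equations for a periodic sequence have an inverse which is bounded in the supremum norm, uniformly in the orbit. By the implicit function theorem, all closed orbits continue holomorphically to one disc $|t-t_0|<\delta$, and they move by $O(\delta)$.

Let $\ell=\ell_\gamma(t_0)$. For small $\delta$ we have $|\ell_\gamma(t)-\ell|\leq\ell/2$ and $\|P_\gamma(t)\|\leq e^{C\ell}$. The complexified stable and unstable cones persist, so $P_\gamma(t)$ has no eigenvalue with modulus in $[e^{-c\ell},e^{c\ell}]$. Hence \eqref{e:zk} converges uniformly for $t$ in the disc and $s$ near a large real $s_0$.

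Let $c_j(t)$ be the Taylor coefficients of $\zeta_k$ at $s_0$. The functions $j^{-1}\log|c_j|$ are subharmonic and uniformly bounded above. They tend to $-\infty$ at each real $t$, since $\zeta_k(t,\cdot)$ is then entire. The diameter has positive harmonic measure in each half-disc, so they tend to $-\infty$ locally uniformly in the disc. Thus $\zeta_k$ is holomorphic on the product of the disc and $\CC$.
\end{proof}

\subsection{Reduction to products}

For $K=\sum_iu_i\otimes v_i\in\cH^k\otimes\cH_*^k$ define the distributional form of top degree
\[
D_K=\sum_i\star u_i\wedge v_i.
\]
Let $\cN^k$ be the space of $K$ such that $\int_MhD_K=0$ for all $h\in C^\infty(\Sigma)$. In the Riemannian setting we require in addition that $K$ be \emph{symmetric}, that is, a combination of tensors $u\otimes\cJ^*u$. For symmetric $K$, the map $\cJ^*$ multiplies both $D_K$ and the volume form by $(-1)^{n+1}$, so
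\begin{equation}\label{e:even}
\int_M(\phi\circ\cJ)D_K=\int_M\phi\,D_K,\qquad\phi\in C^\infty(M).
\end{equation}
Note that $\cN^0=0$, since $\cH^0$ and $\cH_*^0$ consist of constants.

\begin{lemm}\label{l:reduce}
If $\cN^k=0$ for all $k\leq n$ at some element of $\sA$, then there are minimal elements arbitrarily close to it.
\end{lemm}

\begin{proof}
Put
\[
\cE^k=\{u\in\cH^k:u\text{ is exact}\},\qquad\cF^k=\{u\in\cH^k:\star u\text{ is exact}\}.
\]
By \S\ref{s:families} we can pass to a nearby $\alpha$ where all $\cN^k$ still vanish and the dimensions of all $\cE^k,\cE_*^k,\cF^k,\cF_*^k$ are locally constant. We claim that for every $k$,
\begin{equation}\label{e:either}
(\cE^k=0\text{ or }\cE_*^k=0)\quad\text{and}\quad(\cF^k=0\text{ or }\cF_*^k=0).
\end{equation}
If not, take nonzero $u,v$ with $(u,v)$ in $\cE^k\times\cE_*^k$ or in $\cF^k\times\cF_*^k$. In the Riemannian setting take $v=\cJ^*u$. Given $h$, extend them to smooth families $u_t,v_t$ in the corresponding spaces for $\alpha^{th}$. The operator $\star$ of $\alpha^{th}$ is $(1+th)^{k-n-1}\star$. Consider the smooth function
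\[
I(t_1,t_2,t_3)=\int_M(1+t_3h)^{k-n-1}\,\alpha\wedge(d\alpha)^{n-k}\wedge u_{t_1}\wedge v_{t_2}.
\]
When $t_3=t_1$ or $t_3=t_2$, this is the pairing of a closed form with an exact one. So $I$ vanishes on two different planes, and $dI(0)=0$. The equation $\partial_{t_3}I(0)=0$ says that $\int h\,{\star}u\wedge v=0$. Hence $u\otimes v\in\cN^k$, a contradiction. This proves \eqref{e:either}.

We now show by induction that $\cP^k=\cH^k$ and $\cP_*^k=\cH_*^k$. By Lemma~\ref{l:step} this gives minimality. Assume it in degrees below $k$. Then $\cH^k$ and $\cH_*^k$ are both isomorphic to $H^k(M;\CC)$. By Poincar\'e duality, $\cF^k$ and $\cF_*^k$ are the left and right kernels of $\int\star u\wedge v$ on $\cH^k\times\cH_*^k$. They have equal dimension, so both vanish by \eqref{e:either}.

It follows that the annihilator of $\cH_*^k$ in $\cP^k$ is a complement to $\cH^k$. It is invariant under the nilpotent operator $\cL_X$. If $\cP^k\neq\cH^k$, it therefore contains $u$ with $\cL_Xu=0$ and $du\neq0$. Then $\iota_Xdu=0$, and Lemma~\ref{l:step} gives $L^{n-k}du=0$. This is impossible for $k=n$. For $k<n$ it shows that $\cE^{k+1}\neq0$. Since $\dim\cP_*^k=\dim\cP^k$, the same argument gives $\cE_*^{k+1}\neq0$, contradicting \eqref{e:either}. Hence $\cP^k=\cH^k$, and $\cP_*^k=\cH_*^k$ by dimension.
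\end{proof}

By Lemmas~\ref{l:analytic} and~\ref{l:reduce}, Proposition~\ref{p:main} is reduced to the following statement, which occupies the rest of the paper.

\begin{prop}\label{p:product}
Every connected component of $\sA$ contains an element for which $\cN^k=0$ for $1\leq k\leq n$.
\end{prop}

\subsection{Pullbacks to stable leaves}

Call $\alpha$ \emph{leafwise injective} if, for all $k\leq n$, no nonzero element of $\cH^k$ pulls back to zero on every stable leaf, and no nonzero element of $\cH_*^k$ pulls back to zero on every unstable leaf. This does not follow from \eqref{e:unique}, since the pullback keeps only some components of a form.

\begin{lemm}\label{l:leaf}
Let $\gamma$ be a scalar orbit of $\alpha$. There are finitely many loops and an arbitrarily small $h$, vanishing near $\pi(\gamma)$ and to second order on these loops, with the following property. Every element of $\sA$ which agrees with $\alpha^h$ near $\gamma$ and near these loops is leafwise injective.
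\end{lemm}

\begin{proof}
We treat $\cH^k$. The argument for $\cH_*^k$ is the same, with time reversed and further loops. Use the coordinates of \S\ref{s:scalar}. The weak stable leaf through a point $(x_0,0)$ near the origin meets the transversal in a Lagrangian graph $x=x_0+Sy+O(|y|^2)$. We call the symmetric matrix $S$ its slope.

We first arrange that there are homoclinic points $(x_i,0)$, on distinct loops and with slopes $S_i$, such that
\begin{equation}\label{e:unisolvent}
\text{no nonzero polynomial of degree $\leq2n$ in $(x,S)$ vanishes at all the $(x_i,S_i)$.}
\end{equation}
Homoclinic points stay dense in $\{y=0\}$ after finitely many loops are removed. So, adding one point at a time, we can choose the $x_i$ so that \eqref{e:unisolvent} holds for some symmetric matrices $S_i$. It then holds for an open dense set of such tuples.

Now perturb by $h$ supported near a short arc of the $i$-th loop after $(x_i,0)$, away from $\gamma$, the other loops and the rest of this loop, and vanishing to second order on the arc. The first variation of $S_i$ is, up to sign, the quadratic form $\int\operatorname{Hess}h(d\varphi_rw,d\varphi_rw)\,dr$ on $E_s$. This can be any quadratic form, since $d\pi$ maps $E_s$ injectively to the normal space of the arc. The slopes therefore move independently in open sets, and we obtain \eqref{e:unisolvent}.

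Take any element of $\sA$ as in the statement. It has the same slopes, and \eqref{e:cross} still describes its flow near the backward orbits of the points $(x_i,0)$ and near $\gamma$. Suppose that $u\in\cH^k\setminus0$ pulls back to zero on all stable leaves. Since $\iota_Xu=0$ and $\cL_Xu=0$, we may view $u$ as a form on the transversal. By the wavefront set condition it is smooth in $x$ with values in distributions of $y$. So it has a Taylor expansion
\[
u\sim\sum_{a,I}x^a\,u_{a,I}(y)\wedge dx_I,
\]
where the $u_{a,I}$ are forms of degree $k-|I|$ on a small ball in $y$. Some $u_{0,I}$ is nonzero, by \eqref{e:unique}, invariance, and density of the weak stable leaf of $\gamma$. Hence the least value $p$ of $|a|+2|I|$ with $u_{a,I}\neq0$ satisfies $p\leq2k$.

By \eqref{e:cross}, the $m$-th preimage of the leaf through $(x_i,0)$ is the graph
\[
x=\mu^mx_i+\mu^{2m}(S_i+mS_i')y+O_{C^\infty}(m^2\mu^{3m}),
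\]
where the matrix $S_i'$ does not depend on $m$. The pullback of $u$ to this graph vanishes. Dividing it by $\mu^{pm}$ gives, in distributions,
\[
\sum_{|a|+2|I|=p}x_i^a\,u_{a,I}\wedge\big((S_i+mS_i')dy\big)_I\to0\qquad\text{as }m\to\infty.
\]
The left side is a polynomial in $m$, so it is identically zero. Put $m=0$ and use \eqref{e:unisolvent}. For each $a$, we find that
\[
\sum_{2|I|=p-|a|}u_{a,I}\wedge dx_I
\]
vanishes on every Lagrangian subspace $dx=S\,dy$, and so by continuity on every Lagrangian subspace. This form is primitive, being a component of fixed bidegree of a Taylor coefficient of $u$. Primitive $k$-covectors vanishing on all Lagrangian subspaces form a proper invariant subspace of an irreducible representation of the symplectic group. Hence they are zero, which contradicts the choice of $p$.
\end{proof}

\subsection{Choice of the flow}\label{s:choice}

We will need to vary the return maps of two scalar orbits without changing $\dim\cN^k$. The orbits produced directly by Lemma~\ref{l:deform} may not allow this, since the dimension could jump exactly when they are scalar. We therefore construct a family of flows in which new scalar orbits occur densely.

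\begin{lemm}\label{l:choice}
Every component of $\sA$ contains a leafwise injective $\alpha$ with two scalar orbits $\gamma_\pm$ and a closed set $Z\subset\Sigma$ such that:
\begin{enumerate}
\item the dimensions of $\cH^k,\cH_*^k,\cN^k$ are the same for all $\alpha^h$ with $h$ small and $h|_Z=0$;
\item on some $2n^2$-dimensional space of functions $h$ vanishing near $Z$, the map $h\mapsto(A_{\gamma_-},A_{\gamma_+})(\alpha^h)$ has bijective differential at $0$.
\end{enumerate}
\end{lemm}

In (2) we follow the continuations of the orbits and use any smooth frames of $E_u$.

\begin{proof}
Use Lemma~\ref{l:deform} to make a closed orbit $\gamma$ scalar, and apply Lemma~\ref{l:leaf}. Choose $B_1,\dots,B_l$ generating a dense subsemigroup of $\mathrm{SL}_n(\RR)$, for instance the elementary matrices with off-diagonal entry $\pm1$ or $\pm\sqrt2$. Choose further loops $\beta_1,\dots,\beta_l,\beta_-,\beta_+$ and apply Lemma~\ref{l:deform} to each in turn, avoiding all the other loops chosen so far.

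We obtain $\alpha_0$ in the given component with $A_{\beta_i}\in\RR_+B_i$. We also obtain spaces $\mathscr V_\pm$ of functions as in Lemma~\ref{l:deform}(3) for $\beta_\pm$. Their supports avoid the projections of $\gamma$ and of all the other chosen loops. Let $Z$ be a closed neighborhood of the projections of $\gamma$, $\beta_1,\dots,\beta_l$ and the loops of Lemma~\ref{l:leaf}, disjoint from these supports. Shrink the transversal so that orbits stay over $Z$ between consecutive returns. Put
\[
\mathscr C=\{\alpha_0^h:h|_Z=0,\ h\text{ small}\}.
\]
All elements of $\mathscr C$ are leafwise injective and have the same return map $f$ and the same $A_{\beta_i}$. For each of them, $\mathscr V_\pm$ still moves the matrix of the continuation of $\beta_\pm$ by a local diffeomorphism. By \S\ref{s:families}, (1) holds on a nonempty open subset of $\mathscr C$. So it suffices to show that scalar orbits satisfying (2) exist for a dense set of $\alpha\in\mathscr C$.

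Start with any $\alpha\in\mathscr C$. By density of the semigroup, after an arbitrarily small perturbation from $\mathscr V_-$, the product of $A_{\beta_-}$ and some word in the $A_{\beta_i}$ is a positive scalar. Let $F_1,\dots,F_q$ be the transition maps of the corresponding sequence of loops, with $F_1$ that of $\beta_-$, and let $A_1,\dots,A_q$ be their matrices.

We look for a closed orbit which follows these loops and makes $m$ turns around $\gamma$ between consecutive ones. In the notation of \eqref{e:cross}, the equations are
\[
F_i(x_i',\mu^my_i')=(\mu^mx_{i+1},y_{i+1}),\qquad i\in\mathbb Z/q\mathbb Z.
\]
As $m\to\infty$ they converge in $C^\infty$ to $F_i(x_i,0)=(0,y_{i+1})$. The loops give a solution of the limit system, and it is nondegenerate because the $A_i$ are invertible. So the closed orbit $\gamma_-$ exists for large $m$, and $(x_i,y_i)$ converge smoothly in the parameter from $\mathscr V_-$.

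By \eqref{e:cross}, $\mu^mdf^m\to\diag(I,0)$ along each passage near $\gamma$. Hence $\mu^{qm}A_{\gamma_-}\to A_q\cdots A_1$ in suitable frames, with $C^1$ convergence in the parameter. The limit is a local diffeomorphism whose value at the current parameter is scalar. For large $m$, a further arbitrarily small perturbation from $\mathscr V_-$ therefore makes $A_{\gamma_-}$ exactly scalar, with bijective differential along $\mathscr V_-$.

The projection of $\gamma_-$ avoids the supports of $\mathscr V_+$. Construct $\gamma_+$ in the same way from $\beta_+$ and $\mathscr V_+$. Then (2) holds on $\mathscr V_-\oplus\mathscr V_+$.
\end{proof}

From now on $\alpha$ is as in Lemma~\ref{l:choice} and $1\leq k\leq n$. We show that $\cN^k=0$.

\subsection{Rescaling}\label{s:rescale}

Choose a point $z_0$ whose orbit tends to $\gamma_\pm$ as time tends to $\pm\infty$. In the Riemannian setting we require that $q_0=\pi(z_0)$ lies outside $Z$, lies on no closed geodesic, and is visited only once by the geodesic of $z_0$. This is possible: $\pi(\gamma_-)\not\subset Z$ by Lemma~\ref{l:choice}(2), and the other two conditions exclude only countably many points of the orbit.

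Take coordinates $w=(r,x,y)\in\RR\times\RR^n\times\RR^n$ centered at $z_0$ whose three coordinate subspaces are tangent at $z_0$ to $X$, $E_u$, $E_s$. We choose them so that
\[
d\alpha(z_0)=\sum_{i,j}(W^{-1})_{ij}\,dx_i\wedge dy_j\qquad\text{with $W$ symmetric.}
\]
In the Riemannian setting we also arrange that $\pi(r,x,y)=(r,x+y)$ in coordinates on $\Sigma$. This is possible since $d\pi$ maps both $E_u$ and $E_s$ isomorphically to the normal space of the geodesic. Symmetry of $W$ is then automatic, because the vertical space is Lagrangian.

Consider the family $\alpha^{h_t}$, $t\in\RR^N$, where $h_t$ is linear in $t$. It ranges over the sum of the space in Lemma~\ref{l:choice}(2) and a finite dimensional space of \emph{additional functions}, to be chosen in \S\ref{s:fiber}. These will vanish near $Z$ and near the closure $Z'$ of the projected orbit of $z_0$.

The point $z_0$ has a smooth continuation $z_t$ as a heteroclinic point, independent of the additional parameters. Pull back $\alpha^{h_t}$ by a smooth family of diffeomorphisms taking $z_0$ to $z_t$, equal to the identity at $t=0$ and independent of the additional parameters. In the Riemannian setting use lifts of diffeomorphisms of $\Sigma$. Call the result $\alpha_t$. Then $z_0$ is heteroclinic for all $\alpha_t$. Put
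\[
\sigma_j(t,w)=(t/j,e^{-j}w).
\]
Families of forms on $M$ are pulled back by such maps for each fixed $t$.

\begin{lemm}\label{l:rescale}
After a linear change of parameters, write $t=(t_-,t_+,t')$, where $t_\pm$ are real $n\times n$ matrices and $t'$ are the additional parameters. There is an injective linear map $u\mapsto u^\flat$ from $\cH^k$ to tempered $k$-forms on $\RR^n$ which are invariant under a fixed dilation by $\mu\in(0,1)$, and there are numbers $\theta_j\in(\mu,1]$, with the following property.

Let $u_t$ be a smooth family in the spaces $\cH^k$ of $\alpha_t$, and let $\Gamma'$ be a closed conic neighborhood of
\[
\Gamma_u^\infty=\{d_{t,w}\langle\eta,e^{t_-}y\rangle:\eta\in\RR^n\setminus0\}.
\]
Then, over any compact set, $\sigma_j^*\Gamma_u\subset\Gamma'$ for large $j$, and
\[
\sigma_j^*u\to(\theta e^{t_-}y)^*u_0^\flat\quad\text{in }\cD'_{\Gamma'}
\]
along each subsequence on which $\theta_j\to\theta$. The same holds for $\cH_*^k$ and $\Gamma_s$, with $e^{t_+}x$ in place of $e^{t_-}y$ and with their own $\mu,\theta_j$.
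\end{lemm}

\begin{proof}
Let $A_{\gamma_-}=\mu^{-1}I$, and let $f_t$ be the return map of $\alpha_t$ on a transversal to $\gamma_-$. Choose coordinates $(\mathsf x,\mathsf y)$ on it, smooth in $t$, in which the local unstable and stable manifolds are $\{\mathsf y=0\}$ and $\{\mathsf x=0\}$, and which at $t=0$ are those of \S\ref{s:scalar}.

Let $u^\flat$ be the pullback of $u\in\cH^k$ to $\{\mathsf x=0\}$. It is invariant under $\mathsf y\mapsto\mu\mathsf y$, so it extends uniquely to an invariant form on $\RR^n$, which is tempered. If $u^\flat=0$, then $u$ pulls back to zero on a dense set of stable leaves, and hence on all of them. Leafwise injectivity then gives $u=0$.

Following orbits backwards gives maps $F_t$ from a neighborhood of $z_0$ to the transversal, with $F_t(z_0)=(\mathsf x_t,0)$. The differential of $\mathsf y\circ F_0$ at $z_0$ has kernel $\RR X\oplus E_u$. After a linear symplectic change of $(\mathsf x,\mathsf y)$ preserving the axes, it equals $y$. Write $e^{-j}=\theta_j\mu^{m_j}$ with $m_j$ an integer and $\theta_j\in(\mu,1]$. Put $m=m_j-m_0$, where $m_0$ is large depending on the compact set, so that the orbits below stay in the chart. Then, with errors in $C^\infty$ in $(t,w)$,
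\[
F_{t/j}(e^{-j}w)=\big(\mathsf x_0+o(1),\ \mu^m(\mu^{m_0}\theta_jy+o(1))\big).
\]

Apply $f_{t/j}^{-1}$ to this point $m$ times, and after $i$ steps use the variables $(\mu^{-i}\mathsf x,\mu^{i-m}\mathsf y)$. The maps $f_t$ preserve the axes, and $f_0$ is in normal form. So in these variables each step has the form
\[
\mathrm{Id}+j^{-1}\diag(a(t),b(t))+O_{C^\infty}\big(\mu^m+j^{-2}+j^{-1}(\mu^i+\mu^{m-i})\big).
\]
Here $a,b$ are linear in $t$: they are the logarithmic derivatives of the two blocks of $df_t^{-1}(0)$. The errors sum to $O(j^{-1})$, and $m/j\to|\log\mu|^{-1}$. Put $t_-=b(t)/|\log\mu|$. Then the maps
\[
\Phi_j(t,w)=\big(t/j,\ f_{t/j}^{-m}F_{t/j}(e^{-j}w)\big)
\]
converge in $C^\infty$ to $\big(0,(0,\mu^{m_0}\theta e^{t_-}y)\big)$.

The maps $\Phi_j$ and $\sigma_j$ differ by motion along orbits. The forms $u_t$ and the cone $\Gamma_u$ are flow invariant and annihilate $X_t$. So $\sigma_j^*u=\Phi_j^*u$ and $\sigma_j^*\Gamma_u=\Phi_j^*\Gamma_u$. The convergence now follows from Lemma~\ref{l:wf} and (W1), since restriction to $E_s$ is injective on $E_u^*$.

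The argument at $\gamma_+$ is the same and defines $t_+$. The return maps on $E_s$ and $E_u$ are inverse transposes of each other. So by Lemma~\ref{l:choice}(2), $(t_-,t_+,t')$ are linear coordinates on the parameter space.
\end{proof}

Let $K\in\cN^k$. By Lemma~\ref{l:choice}(1), it extends to $K_t=\sum_iu_{i,t}\otimes v_{i,t}$ in the space $\cN^k$ of $\alpha_t$, where $u_{i,t},v_{i,t}$ are smooth families in $\cH^k,\cH_*^k$. Put $D_t=D_{K_t}$. By Lemma~\ref{l:wf},
\[
\WF(D)\subset\Gamma:=\Gamma_u\cup\Gamma_s\cup(\Gamma_u+\Gamma_s).
\]
Define $\Gamma^\infty$ in the same way from $\Gamma_u^\infty,\Gamma_s^\infty$. Put $c=2(n-k)+1$ and $D^{(j)}=e^{cj}\sigma_j^*D$.

The forms $e^{cj}\sigma_j^*(\alpha_t\wedge(d\alpha_t)^{n-k})$ converge in $C^\infty$ to the constant form $(\alpha\wedge(d\alpha)^{n-k})(z_0)$. By Lemma~\ref{l:rescale} and (W2), over compact sets and for large $j$, the $D^{(j)}$ are bounded in $\cD'_{\Gamma'}$ for any closed conic neighborhood $\Gamma'$ of $\Gamma^\infty$.

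Fix a subsequence on which both sequences $\theta_j$ converge, and absorb the limiting dilations into the maps $\flat$. Write $u_i^\flat=u_{i,0}^\flat$, $v_i^\flat=v_{i,0}^\flat$, and regard $k$-forms on $\RR^n$ as distributions with values in $\wedge^k\CC^n$, with its standard bilinear pairing. Along the subsequence, $D^{(j)}$ converges to
\begin{equation}\label{e:limit}
D_t^\infty=c_0\sum_i\big\langle(\wedge^kW)\big((e^{t_-})^*u_i^\flat\big)(y),\ \big((e^{t_+})^*v_i^\flat\big)(x)\big\rangle\,dr\,dx\,dy,\qquad c_0\neq0.
\end{equation}

\subsection{Integration over the fibers}\label{s:fiber}

Let $\cO$ be the set of real $n\times n$ matrices with no eigenvalue in $(-\infty,0]$. The set $\log\cO$ of their principal logarithms is open and star-shaped about $0$, and $\exp:\log\cO\to\cO$ is a diffeomorphism. Fix $\psi\in C_c^\infty(\{|x|<2\})$ equal to $1$ for $|x|\leq1$.

\begin{lemm}\label{l:fiber}
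The additional functions can be chosen so that the following holds. Let $\rho(t)$ be a test function supported in $\{t_\pm\in\log\cO\}$, and let $b\in C_c^\infty(\RR^{n+1})$ have vanishing moments of all orders $\leq c$. Then
\begin{equation}\label{e:fiber}
\lim_{l\to\infty}\int\rho(t)\int b(r,x+y)\,\psi(e^{-l}x)\,D_t^\infty\,dt=0.
\end{equation}
\end{lemm}

\begin{proof}
In the contact setting $D_t=0$, so $D^\infty=0$ and no additional functions are needed. Consider the Riemannian setting, and write $q=(r,x+y)$.

\emph{1. Points of the fiber near $z_0$.} If $t_\pm\in\log\cO$ and $x,y\neq0$, then the map $t\mapsto(e^{t_-}y,e^{t_+}x)$ is a submersion. So there no covector of $\Gamma^\infty$ has zero $dt$ component. Let $\mathcal T\subset\{t_\pm\in\log\cO\}$ be compact and star-shaped about $0$, and let
\[
\mathcal S=\{e^{-1}\leq|x|\leq2,\ |q|\leq\tfrac1{10}\}.
\]
By Lemma~\ref{l:rescale} there is $j_0$ such that, for $j\geq j_0$, no covector of $\sigma_j^*\Gamma$ over $\mathcal T\times\mathcal S$ has zero $dt$ component. By (W3), for test functions $\tilde\rho$ supported in $\mathcal T$,
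\begin{equation}\label{e:annulus}
\Big\|\int\tilde\rho(t)D_t^{(j)}dt\Big\|_{C^{c+1}(\mathcal S)}\leq C\|\tilde\rho\|_{C^{R'}},\qquad j\geq j_0.
\end{equation}
All this holds for any choice of additional functions, with constants depending on the choice.

\emph{2. The rest of the fiber.} Begin with no additional functions. Let $\mathcal B$ be the compact set of $(z,\xi)$ with $\pi(z)=q_0$, $|\xi|=1$, such that $\Gamma$ contains the covector $(0,\xi)$ over $(0,z)$. It is invariant under $\cJ$. By step~1, $z_0$ is the only possible base point of $\mathcal B$ near $z_0$. So the part $\mathcal B'$ of $\mathcal B$ with $z\notin\{z_0,\cJ z_0\}$ is compact.

Take $(z,\xi)\in\mathcal B'$ and write $\xi=\iota_{w_u+w_s}d\alpha$ with $w_u\in E_u$, $w_s\in E_s$. Suppose we add a function $h$. By \eqref{e:Xh} and \eqref{e:cones}, the covector of $\Gamma$ over $(0,z,\xi)$ acquires the new component
\[
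\tau_h=\int_{\RR}dh(Y(r))\,dr,\qquad
Y(r)=\begin{cases}-d\pi\,d\varphi_rw_u,&r<0,\\ \phantom{-}d\pi\,d\varphi_rw_s,&r>0.\end{cases}
\]
The field $Y$ is normal to the geodesic of $z$ and decays exponentially. On at least one half-line it has no zeros. By the choice of $q_0$, this geodesic is not closed and avoids $Z\cup Z'$ for small $r\neq0$.

Take a short arc of it outside $Z\cup Z'$ on which $Y\neq0$. Take $h$ supported near the arc and vanishing on it, with $\int dh(Y)\,dr\neq0$ over the arc. Multiply $h$ by standard cutoffs to thinner and thinner tubes around the arc. Then $dh$ stays bounded, is unchanged on the arc, and tends to zero pointwise off it. The rest of the geodesic meets the arc at only countably many times. By dominated convergence, $\tau_h\neq0$ for a thin enough tube.

The condition $\tau_h\neq0$ is open in $(z,\xi)$, and adding parameters can only shrink $\mathcal B$. So finitely many additional functions make $\mathcal B'$ empty. Fix them, then fix $\mathcal T\supset\operatorname{supp}\rho$ and a large $j_0$.

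Over a small neighborhood of $q_0$, put $\psi_1=\psi(e^{j_0}x)$ and $\psi_2=1-\psi_1-\psi_1\circ\cJ$. The function $\psi_2$ vanishes near $z_0$ and $\cJ z_0$. By (W3), on a neighborhood of the fiber and for $\tilde\rho$ supported near $0$,
\begin{equation}\label{e:outer}
\Big\|\int\tilde\rho(t)\psi_2D_t\,dt\Big\|_{C^{c+1}}\leq C\|\tilde\rho\|_{C^{R'}}.
\end{equation}

\emph{3. Summation over scales.} Since $K_t\in\cN^k$, \eqref{e:even} gives for large $m$
\begin{equation}\label{e:zero}
0=e^{cm}\int\rho(t)\int b(e^mq)\,(2\psi_1+\psi_2)\,D_{t/m}\,dt.
\end{equation}
The moment condition implies $|\int b(e^iq)\phi(q)\,dq|\leq Ce^{-(c+1)i}\|\phi\|_{C^{c+1}}$ for $i\geq0$. Use this together with \eqref{e:outer} for $\tilde\rho(t)=m^N\rho(mt)$. The contribution of $\psi_2$ to \eqref{e:zero} is then $O(e^{-m}m^{N+R'})$.

Next, fix a large $l$ and write
\[
\psi_1=\psi(e^{m-l}x)+\sum_{j=j_0}^{m-l-1}\psi_3(e^jx),\qquad\psi_3(x)=\psi(x)-\psi(ex).
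\]
After rescaling, the $j$-th summand contributes twice
\[
e^{c(m-j)}\int\rho_j(t)\int b(e^{m-j}q)\,\psi_3(x)\,D_t^{(j)}\,dt,\qquad\rho_j(t)=(m/j)^N\rho(mt/j).
\]
Here $\operatorname{supp}\rho_j\subset\mathcal T$, the inner integrand is supported in $\mathcal S$, and $m/j\leq1+m-j$. By \eqref{e:annulus} this contribution is $O(e^{-(m-j)}(1+m-j)^{N+R'})$, uniformly in $j,m,l$.

The term $\psi(e^{m-l}x)$ contributes twice the integral in \eqref{e:fiber}, with $D^{(m)}$ in place of $D^\infty$. Let $m\to\infty$ along the chosen subsequence. We find that the integral in \eqref{e:fiber} is bounded by $C\sum_{i>l}e^{-i}(1+i)^{N+R'}$, which tends to zero as $l\to\infty$.
\end{proof}

\subsection{The limiting identity}

We now finish the proof of Proposition~\ref{p:product} by deducing $K=0$ from \eqref{e:limit} and \eqref{e:fiber}.

Take $\rho=\rho_-(t_-)\rho_+(t_+)\rho'(t')$ with $\int\rho'=1$, and put
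\[
U_i=\int\rho_-(t_-)(e^{t_-})^*u_i^\flat\,dt_-,\qquad V_i=\int\rho_+(t_+)(e^{t_+})^*v_i^\flat\,dt_+.
\]
For $Q\in\cO$, the Fourier transform of $(Q^T)^*u^\flat$ is $(\det Q)^{-1}(\wedge^kQ)\,\widehat{u^\flat}(Q^{-1}\xi)$. The orbit maps of $\GL_n(\RR)$ on $\RR^n\setminus0$ are submersions. So $U_i,V_i$ and their Fourier transforms are smooth away from the origin. By dilation invariance, their derivatives of order $j$ there are $O(|\cdot|^{-k-j})$ and $O(|\xi|^{k-n-j})$ respectively.

Since $k\geq1$, no nonzero $k$-form with polynomial coefficients is invariant under a dilation. This has two consequences. First, $\widehat U_i,\widehat V_i$ are locally integrable functions, with no part supported at $0$. Second, the maps
\begin{equation}\label{e:injective}
u\mapsto\widehat{u^\flat}\big|_{\RR^n\setminus0}\quad\text{on }\cH^k,\qquad
v\mapsto\widehat{v^\flat}\big|_{\RR^n\setminus0}\quad\text{on }\cH_*^k
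\end{equation}
are injective.

In \eqref{e:fiber} take $b(r,\cdot)=b_1(r)\Delta^Rb_0$, where $\int b_1=1$, $b_0\in C_c^\infty(\RR^n)$, and $R$ is large. The smooth function $x\mapsto\int\Delta^Rb_0(x+y)U_i(y)\,dy$ decays like a high power of $|x|^{-1}$. So we may pass to the limit in $l$ and use Parseval's formula. This gives
\[
\int\hat b_0(-\xi)\,|\xi|^{2R}\sum_i\big\langle(\wedge^kW)\widehat U_i(\xi),\widehat V_i(\xi)\big\rangle\,d\xi=0.
\]
As $b_0$ is arbitrary, the sum vanishes at every $\xi\neq0$. As $\rho_\pm$ are arbitrary, for each fixed $\xi\neq0$ we obtain
\begin{equation}\label{e:final}
\sum_i\big\langle\wedge^k(Q_+^TWQ_-)\,\widehat{u_i^\flat}(Q_-^{-1}\xi),\ \widehat{v_i^\flat}(Q_+^{-1}\xi)\big\rangle=0
\end{equation}
as a distribution in $(Q_-,Q_+)\in\cO\times\cO$.

Let $\widehat K=\sum_i\widehat{u_i^\flat}\otimes\widehat{v_i^\flat}$, a matrix valued distribution on $\RR^n\times\RR^n$. Fix nonzero vectors $\eta_\pm$ and consider the linear space
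\[
\mathcal R=\{(Q_-,Q_+):Q_-\eta_-=Q_+\eta_+\}.
\]
It meets $\cO\times\cO$. Indeed, since $n\geq2$, there is $\xi\neq0$ which is not a negative multiple of either $\eta_\pm$, and each $\eta_\pm$ is mapped to $\xi$ by a positive multiple of a rotation in $\cO$.

Given a point of $\mathcal R\cap(\cO\times\cO)$, put $\xi=Q_\pm\eta_\pm$. Restrict \eqref{e:final} to a local section through this point of the submersion $(Q_-,Q_+)\mapsto(Q_-^{-1}\xi,Q_+^{-1}\xi)$. This gives a linear equation for $\widehat K$ near $(\eta_-,\eta_+)$. Its coefficients are smooth and equal $\wedge^k(Q_+^TWQ_-)$ at $(\eta_-,\eta_+)$.

We claim that these matrices span $\operatorname{End}(\wedge^k\CC^n)$. They depend polynomially on $(Q_-,Q_+)$, so we may let this pair range over all of $\mathcal R$. Since $W$ is symmetric and invertible, there is a nonempty open set of invertible matrices $B$ for which
\[
\langle W\xi,\xi\rangle=\langle B\eta_-,\eta_+\rangle\neq0\quad\text{for some }\xi\in\RR^n.
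\]
For such $B$ and $\xi$, let $Q_-$ map $\eta_-$ to $\xi$ and the hyperplane $(B^T\eta_+)^\perp$ onto $(W\xi)^\perp$. Then $Q_-$ is invertible and $Q_-^TW\xi=B^T\eta_+$. The matrix $Q_+=W^{-1}Q_-^{-T}B^T$ satisfies $Q_+\eta_+=\xi$ and $Q_+^TWQ_-=B$. So our matrices include $\wedge^kB$ for an open set of $B$. These span the same space as all of $\wedge^k\GL_n(\CC)$, which is $\operatorname{End}(\wedge^k\CC^n)$ by irreducibility and Burnside's theorem. This proves the claim.

Finitely many of the equations therefore force $\widehat K=0$ near $(\eta_-,\eta_+)$. Thus $\widehat K=0$ on $(\RR^n\setminus0)\times(\RR^n\setminus0)$, and the injectivity of the maps \eqref{e:injective} gives $K=0$. This proves Proposition~\ref{p:product}, and with it Proposition~\ref{p:main} and the Theorem.\qed

\end{document}
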